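\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\def\Diff{\mathrm{Diff}}
\def\Leb{\mathrm{Leb}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cB{\mathcal B}
\def\bn{\mathbf n}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{conjecture}[proposition]{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{corollary}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Open and dense coexistence of chaotic and elliptic behaviors among analytic, symplectic surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
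Among the analytic (or smooth) symplectic diffeomorphisms of a closed surface which have an elliptic periodic point, we prove that an open and dense subset has positive metric entropy. We settle two conjectures of Berger, one of them the analytic form of Herman's positive entropy conjecture, and we show that chaotic and elliptic behaviors coexist robustly in every orientation preserving isotopy class.
\end{abstract}

\begin{theo}[Main result]\label{main}
Let $(S,\Omega)$ be a closed, analytic, symplectic surface and let $r\in\{\infty,\omega\}$. There is an open set $\cO^r\subset \Diff^r_\Omega(S)$, whose closure contains every map with a non-hyperbolic periodic point, such that every $f\in\cO^r$:
\begin{enumerate}
\item has positive metric entropy,
\item displays elliptic islands.
\end{enumerate}
\end{theo}

Surfaces are connected, $\Diff^r_\Omega(S)$ is the group of $C^r$ diffeomorphisms preserving $\Omega$, and $C^\omega$ means real analytic. Analytic maps carry the usual inductive limit topology, in which a sequence converges if it does so uniformly on some complex neighborhood of $S$. We write $\Leb$ for the area and $\Lambda(z)=\lim\frac1n\log\|D_zf^n\|$ for the Lyapunov exponent. By Pesin's formula, $f$ has \emph{positive metric entropy} exactly when $\Lambda>0$ on a set of positive area. A periodic point is \emph{non-hyperbolic} if its eigenvalues have modulus one, and \emph{elliptic} if they are not real. By an \emph{elliptic island} we mean a disk with smooth boundary, such that some iterate of $f$ acts on this boundary as an irrational rotation.

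\begin{remark}
The set $\cO^r$ is even open for the $C^4$ topology. Its islands are KAM islands around an elliptic periodic point. In particular, both $\{\Lambda>0\}$ and $\{\Lambda=0\}$ have positive area.
\end{remark}

\section{Introduction}
\subsection{History of the problem and further results}

Katok \cite{Ka79} showed that every surface carries a smooth symplectic map with positive metric entropy, and Gerber \cite{Ge85} gave analytic examples in pseudo-Anosov classes. Coexistence with an elliptic island was achieved by Przytycki \cite{Pr82} for a smooth map of the torus, and by Berger \cite{Be23} for an analytic map of any closed surface. Berger and Turaev \cite{BT19} proved that a smooth symplectic map with a non-hyperbolic periodic point is a $C^\infty$-limit of maps with positive metric entropy, which solved a conjecture of Herman \cite{He98}. The analytic versions were proposed in \cite{Be23}:

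\begin{conjecture}[Berger]\label{conj1}
The identity of the disk can be approximated by analytic symplectic maps with positive metric entropy.
\end{conjecture}
\begin{conjecture}[Berger]\label{conj2}
On a closed surface, every $f\in\Diff^\omega_\Omega(S)$ with an elliptic periodic point lies in the closure of the set of maps with positive metric entropy.
\end{conjecture}

In \cite{Pr82,BT19,Be23} the chaotic region is bounded by heteroclinic links, which a generic perturbation destroys. These works therefore leave open the strong form of the positive entropy conjecture, recalled in \cite{Be23}, according to which positive metric entropy is typical. This strong form fails in the $C^1$ topology, where a generic map is Anosov or has zero metric entropy \cite{Bo02}.

Recently OpenAI \cite{OA26} proved that the standard map of the torus has positive metric entropy for all large parameters, and Slijep\v cevi\'c \cite{Sl26} made this result effective. Combined with Duarte's theorem \cite{Du94}, it gives coexistence for an open and dense set of large parameters of that family. Our work builds on their method; the debt is detailed in \S\ref{idea}.

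Theorem \ref{main} proves Conjecture \ref{conj2}. It also replaces density by openness and density, which is new for $r=\infty$ as well. Its proof rests on the next result. To our knowledge, it gives the first open set of symplectic surface maps with positive metric entropy outside the Anosov ones.

\begin{theo}\label{robust}
For every $\varepsilon>0$ there are a closed square $W\subset\R^2$, a smooth symplectic diffeomorphism $F$ of $\R^2$ supported in the interior of $W$, and an open neighborhood $\cV$ of $F|W$ in the space of symplectic $C^4$ embeddings $W\to\R^2$, such that every $g\in\cV$ leaves invariant a closed disk $\Delta\subset W$ with
\[\Leb\{z\in\Delta:\Lambda(z)>0\}\ge(1-\varepsilon)\,\Leb(W).\]
\end{theo}

Typicality can also be understood in terms of families. A \emph{$k$-family} is a map $a\in[0,1]^k\mapsto f_a\in\Diff^r_\Omega(S)$ such that $(a,z)\mapsto f_a(z)$ is $C^r$; families carry the $C^r$ topology in $(a,z)$. An elliptic point is \emph{non-degenerate} if its eigenvalues are not roots of unity of order $\le4$ and its first Birkhoff invariant is not zero. Near a map with such a point, zero entropy has infinite codimension:

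\begin{theo}\label{families}
Let $r\in\{\infty,\omega\}$ and let $f\in\Diff^r_\Omega(S)$ have a non-degenerate elliptic periodic point. Then $f$ has an open neighborhood $\cU$ such that, for every $k\ge0$, an open and dense set of $k$-families in $\cU$ satisfies $f_a\in\cO^r$ for every $a\in[0,1]^k$.
\end{theo}

Conjecture \ref{conj1} holds on any prescribed complex neighborhood of the disk:

\begin{corollary}\label{disk}
For all $R>1$ and $\varepsilon>0$, there is an analytic symplectic diffeomorphism of the closed unit disk with positive metric entropy, which extends holomorphically to the ball of radius $R$ in $\C^2$ and is $\varepsilon$-close to the identity there.
\end{corollary}

Berger obtained coexistence in the pseudo-Anosov classes and in the identity class of the torus, and asked about the other classes. We obtain all of them:

\begin{corollary}\label{isotopy}
Let $\varepsilon>0$. Every orientation preserving isotopy class of $S$ contains a non-empty open subset of $\Diff^\omega_\Omega(S)$ whose elements have an elliptic island of period one and satisfy $\Leb\{\Lambda>0\}\ge(1-\varepsilon)\Leb(S)$.
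\end{corollary}

We do not prove that positive metric entropy is dense in the whole of $\Diff^r_\Omega(S)$. The maps outside the closure of $\cO^r$ are those near which every map has only hyperbolic periodic points. They are conjectured to be Anosov (see \cite{BT19}). By Theorem \ref{main}, that conjecture would imply that positive metric entropy holds on an open and dense subset of $\Diff^r_\Omega(S)$.

\subsection{Idea and plan of the proof}\label{idea}

Heteroclinic links are hard to restore by small analytic perturbations, so we do without them:
\begin{center}\emph{We build a map of the square whose chaos survives every $C^4$-small perturbation. It then suffices to reproduce this map approximately near an invariant circle.}\end{center}

The map is a smoothed baker's map with a shear on each branch (\S\ref{model}). It is uniformly hyperbolic outside a set of small area, on which we use nothing but bounds on four derivatives. A visit to this set may turn the unstable direction into the stable one and cancel the growth accumulated so far. The shear makes long cancellations rare: the unstable direction is horizontal, whereas the stable direction contains a cubic term at every scale, and a $C^4$ map cannot match one with the other.

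The strategy of Section \ref{chaos} comes from \cite{OA26}. From it we take the idea of measuring the loss with respect to maximal growth, the form of the two main estimates (Propositions \ref{bridge} and \ref{cancel}), and the outline of their proofs: transverse families of curves for the first, and matched scales, polynomial approximation and nested covers for the second. The idea of concluding by a quadratic inequality for the mean loss is from \cite{Sl26}. Those papers use the explicit recurrence of the standard map. We prove the estimates anew for an open set of maps (\S\ref{loss}--\ref{secCancel}), and in \S\ref{scales} we replace their balance across scales by a short counting argument. No result of \cite{OA26,Sl26} is assumed.

In \S\ref{renorm} we reproduce the map near an invariant circle. For a single map, the universality theorem of Gelfreich and Turaev \cite{GT10}, based on \cite{GTS07}, serves this purpose. We give a direct proof, which also works for families. It perturbs the dynamics along a KAM circle, as Asaoka did in \cite{As17}, and realizes a composition of H\'enon maps, as in \cite{GTS07,BT19}. The remaining statements are deduced in \S\ref{end1}--\ref{end2}.

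\section{A robustly chaotic disk}\label{chaos}

This section proves Theorem \ref{robust}. The letter $C$ and the symbol $O(\cdot)$ stand for absolute constants. We take $\epsilon>0$ small in terms of these constants, then an integer $M$ large in terms of $\epsilon$, and finally $\cV$ small in terms of $M$. We often use that a finite family of intervals has a subfamily with the same union and multiplicity at most two.

\subsection{A sheared baker's map}\label{model}

Put $Q_j=[j\epsilon,1-j\epsilon]^2$, $Q=Q_0$ and $W=Q_{-3}$.

There is a smooth symplectic diffeomorphism $\varrho$, supported in the interior of $Q$, which equals the quarter turn $(x,y)\mapsto(1-y,x)$ on $Q_{1/2}$; this tool is classical, see \cite{FS05}. Indeed, let $H$ be the square of the $\ell^p$-distance to the center of $Q$, with $p$ large and even. By homogeneity and symmetry, the quarter turn belongs to the Hamiltonian flow of $H$. Replace $H$ by a function of $H$ which equals $H$ on $Q_{1/2}$ and is constant near $\partial Q$ and beyond.

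Let $s_\beta$ be the flow of a Hamiltonian supported in the interior of $Q$ and equal to $y^2/2$ on $Q_{1/2}$. Thus $s_\beta(x,y)=(x+\beta y,y)$ on $Q_1$ when $|\beta|\le\epsilon/2$. For $0\le i<M$ put
\[A_i(x,y)=(Mx-i,y),\qquad \beta_i=M^{-1/4}(i/M)^3,\]
and define $F=\varrho\circ A_i^{-1}\circ\varrho^{-1}\circ s_{\beta_i}\circ A_i$ on the strip $A_i^{-1}(Q)$. For $j=1,2,3$ let $G_j=Q_j\cap\bigcup_iA_i^{-1}(Q_j)$. Then
\begin{equation}\label{affine}
F(x,y)=\Big(Mx-i+\beta_iy,\ \frac{y+i}M\Big)\quad\text{on }G_1\cap A_i^{-1}(Q).
\end{equation}
Next take a thin annulus surrounding $Q$ in the interior of $Q_{-1}$. Let $F$ be there an integrable map, equal to the identity near the boundary of the annulus, with a circle of golden rotation number and non-zero twist. Elsewhere let $F$ be the identity. Then $F$ is smooth and symplectic. For $p\le4$, $\|D^pF^{\pm1}\|$ is at most $M^p$ times a constant depending only on $\epsilon$.

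Let $g\in\cV$. We may assume that on $Q_{-2}$ the maps $g^{\pm1}$ are $M^{-100}$-close to $F^{\pm1}$ in the $C^4$ norm, so that
\begin{equation}\label{bounds}
\|Dg^{\pm1}\|\le M^2,\qquad \|D^pg^{\pm1}\|\le M^{3(p-1)}\quad(p=2,3,4).
\end{equation}
A golden circle of a smooth integrable twist map persists under $C^4$-small perturbations with the intersection property \cite{He83}. The map $g$ has this property since it preserves the area of disks. So $g$ leaves invariant a closed disk $\Delta$ with $Q\subset\Delta\subset Q_{-1}$. Let $\P$ be the normalized area on $\Delta$ and $\E$ the corresponding mean. Note that $\P(\Delta\setminus G_3)\le C\epsilon$.

\subsection{The loss of growth}\label{loss}

Fix an $M^2$-Lipschitz function $w$ with values in $[\log_M(2M),3]$, equal to $\log_M(2M)$ on $G_3$ and to $3$ outside $G_2$. Then $\log_M\|Dg\|\le w$ everywhere, and $\log_M\|Dg\|\le w-1$ outside $G_2$. All times below are integers. For $z\in\Delta$ and $a\le b$ put $z_j=g^j(z)$ and
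\[N(a,b)=\|D_{z_a}g^{b-a}\|=\|D_{z_b}g^{a-b}\|,\qquad X(a,b)=\sum_{j=a}^{b-1}w(z_j)-\log_MN(a,b).\]
We call $X(a,b)$ the \emph{loss} on $[a,b]$. It is stationary under $\P$, and
\[0\le X(a,b)\le3(b-a),\qquad X(a,c)\ge X(a,b)+X(b,c).\]
Extending an interval by one step increases its loss by an amount in $[0,5]$. On $G_3$ the cone of slopes $\le1$ is invariant, and first coordinates of its vectors are multiplied by at least $M/2$. Hence
\begin{equation}\label{cone}
z_a,\dots,z_{b-1}\in G_3\ \Longrightarrow\ X(a,b)\le(b-a)\log_M4\le\epsilon(b-a).
\end{equation}
An interval $[a,b]$ is \emph{slow} if $X(a,b)>(b-a)/3$.

\begin{lemma}\label{glue}
(i) Let $\ell$ be even and $1/\ell\le\theta\le1/4$. If $X(s,s+\ell)\le\theta\ell$ for every $s\in[a,b]$, then $X(a,b+\ell)\le4\theta(b+\ell-a)$.

(ii) Let $a<t<b$. If no subinterval of $[a,b]$ with endpoint $t$ is slow, then $X(a,b)\le X(a,t)+X(t,b)+\log_M2$.
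\end{lemma}
\begin{proof}
(i) This is a form of the avalanche principle. The norm $N(i,j)$ is the largest determinant of two orbits of $Dg$ which have unit length at the times $i$ and $j$ respectively. So Pl\"ucker's relation gives, for $a\le i\le j\le s$,
\[N(a,j)N(i,s)\le N(a,i)N(j,s)+N(a,s)N(i,j).\]
If $X(a,j)-X(a,i)+X(i,s)+1\le2(j-i)$, the first term on the right is at most half of the left side, and so $X(a,s)-X(a,j)\le X(i,s)+1$. Take $i=s-\ell$ and $j=s-\ell/2$. By induction on $s\le b+\ell$ we get $X(a,s)-X(a,s-\ell/2)\le2\theta\ell$, the case $a+\ell/2\le s\le a+\ell$ being clear. Summing gives $X(a,b+\ell)\le4\theta(b-a)+3\theta\ell$.

(ii) The hypothesis forces $z_{t-1},z_t\in G_2$. Let $v_j$ be a unit vector most contracted by $D_{z_t}g^j$. For $1\le j<b-t$,
\[|\det(v_j,v_{j+1})|\le|Dg^jv_j|\,|Dg^jv_{j+1}|\le\frac{M^{w(z_{t+j})}}{N(t,t+j)N(t,t+j+1)}\le M^{-2j+(2j+1)/3}\le M^{-j}.\]
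By \eqref{affine}, $v_1$ is $O(1/M)$-close to the vertical, hence so is $v^+=v_{b-t}$. Likewise, a unit vector $v^-$ most contracted by $D_{z_t}g^{a-t}$ is $O(1/M)$-close to the horizontal. Therefore $|Dg^{b-t}v^-|\ge|\det(v^-,v^+)|\,N(t,b)\ge N(t,b)/2$, while $|Dg^{a-t}v^-|=1/N(a,t)$. So $N(a,b)\ge N(a,t)N(t,b)/2$.
\end{proof}

\subsection{Segments remain straight up to a regular time}\label{segments}

Fix $z\in\Delta$, a unit vector $e$, a number $m$ of steps, and a sign $\pm$ (forward or backward). Put
\[\gamma_j(s)=g^{\pm j}(z+se),\qquad \tau_j=|\gamma_j'(0)|.\]
The $j$-th step, $0\le j<m$, is \emph{based} at $z_j$ in the forward case and at $z_{-j-1}$ in the backward case. Let $w_j$ be the value of $w$ at that point. The \emph{defect} of the step is
\[d_j=w_j-\log_M(\tau_{j+1}/\tau_j)\ge0 .\]
A step with $d_j<1$ is based in $G_2$, and in all cases $M^{1-d_j}\le\tau_{j+1}/\tau_j\le2M^{1+d_j}$.

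An index $k\in[10,m-10]$ is \emph{regular} if the defects have mean at most $10^{-3}$ on every set of consecutive steps containing $k$. We say that $e$ is \emph{efficient} if $\tau_m\ge\frac12\|D_zg^{\pm m}\|$. In that case $\sum d_j\le X+1$, where $X$ is the loss on the $m$ steps. A cover of multiplicity two then gives
\begin{equation}\label{pliss}
\#\{0\le k<m: k\text{ is not regular}\}\le20+2000(X+1).
\end{equation}

Let $k$ be regular. For $j<k$ we have
\begin{equation}\label{rate}
d_j+\dots+d_k\le(k-j)/500,\qquad M^{0.99(k-j)}\le\tau_k/\tau_j\le M^{1.1(k-j)}.
\end{equation}
The steps with $|j-k|\le9$ have $d_j\le0.01$, so they are based in $G_2$ and expand by at least $M^{0.99}$. By \eqref{affine} it follows that
\begin{equation}\label{slope}
\begin{array}{l}\text{for $|j-k|\le8$, the vector $\gamma'_j(0)$ makes an angle $\le1/M$ with the}\\ \text{horizontal (forward case) or with the vertical (backward case).}\end{array}
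\end{equation}

Put $\nu_j=M^{-10+13d_j}$. With $C$ large, define $K_0=0$ and $K_{j+1}=M^{d_j}(K_j+C\nu_j\tau_j)$.

\begin{lemma}\label{straight}
Let $k$ be regular and $I=\{s:|s|\le M^{-0.1}/\tau_k\}$. For $j\le k$ we have $K_j\le M^{-10-0.9(k-j)}\tau_k$, the curve $\gamma_j$ is defined on $I$, and on $I$:
\[|\gamma_j^{(p)}|\le\tau_jK_j^{p-1}\quad(p=2,3,4),\qquad|\gamma_j'-\gamma_j'(0)|\le M^{-10}\tau_j.\]
Moreover, for $j<k$, along $\gamma_j(I)$ we have $\|Dg^{\pm1}\|\le M^{w_j}$ and $\|D^pg^{\pm1}\|\le\nu_j^{p-1}$ for $p=2,3,4$.
\end{lemma}
\begin{proof}
The bound on $K_j$ follows from \eqref{rate}:
\[K_j=C\sum_{i<j}\nu_i\tau_iM^{d_i+\dots+d_{j-1}}\le CM^{-10}\tau_k\sum_{i<j}M^{-0.96(k-i)}.\]
In particular the bound on $\gamma_j''$ implies the one on $\gamma_j'$. Both hold for $j=0$; assume that they hold for some $j<k$. Then $\gamma_j(I)$ lies within $2M^{-1.09}$ of $\gamma_j(0)$, a distance much smaller than $\epsilon/M$. If the step is based in $G_2$, this curve lies in $G_1$ (forward case) or $F(G_1)$ (backward case), where $F^{\pm1}$ is locally affine, and the last assertion follows. Otherwise $w_j=3$ and $d_j\ge1$, and it follows from \eqref{bounds}. Now the chain rule gives, for $p=2,3,4$,
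\[|\gamma_{j+1}^{(p)}|\le M^{w_j}\tau_jK_j^{p-1}+C\sum_{i=2}^p\nu_j^{i-1}\tau_j^iK_j^{p-i}\le M^{w_j}\tau_j(K_j+C\nu_j\tau_j)^{p-1}.\]
Since $M^{w_j}\tau_j=M^{d_j}\tau_{j+1}$, this is at most $\tau_{j+1}K_{j+1}^{p-1}$.
\end{proof}

\subsection{The two ends of an interval with small loss are almost independent}\label{secBridge}

From now on $\delta=10^{-6}$.

\begin{proposition}\label{bridge}
Let $m\ge10^6$, and let $\phi,\psi:\Delta\to[0,1]$ be continuous, and $M^{m/8}$-Lipschitz on every segment contained in $\Delta$. Then
\[\E\big[\phi\cdot\psi\circ g^m\cdot\mathbf 1_{\{X(0,m)\le\delta m\}}\big]\le C\,\E\phi\,\E\psi+M^{-m/10}.\]
\end{proposition}
\begin{proof}
For $t\in[m/3,2m/3]$ and coordinate vectors $e,e'$, let $E=E(t,e,e')$ be the set of points $z_t$ such that $t-1$ is regular for the $m$ forward steps from $(z_0,e)$, and $m-t-1$ is regular for the $m$ backward steps from $(z_m,e')$. If $X(0,m)\le\delta m$, choose $e,e'$ efficient. By \eqref{pliss}, $z_t\in E(t,e,e')$ for at least $m/4$ values of $t$. So it suffices to prove, for each $(t,e,e')$, that
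\begin{equation}\label{prod}
\int_E\phi\circ g^{-t}\cdot\psi\circ g^{m-t}\,d\Leb\le C(\E\phi+M^{-m/8})(\E\psi+M^{-m/8}).
\end{equation}

Put $U=\det(e,g^{-t}(\cdot))$ and $V=\det(e',g^{m-t}(\cdot))$. Let $z_t\in E$; then $z_{t-1},z_t\in G_2$. The function $U$ is constant on the forward curve $\gamma_t$, and $|\nabla U|=|\gamma_t'|$ there because $g$ is symplectic. By Lemma \ref{straight} and \eqref{slope}, $\gamma_{t-1}$ is almost a horizontal segment of length $2M^{-0.1}$ centered at $z_{t-1}$, with almost constant speed. So it crosses from left to right the rectangle $A_i^{-1}(Q_1)\subset G_1$ which contains $z_{t-1}$. By \eqref{affine}, the image of this crossing contains a graph $\gamma^u\ni z_t$ over $[2\epsilon,1-2\epsilon]$ of slope $\le1/M$, on which $|\nabla U|$ varies by a factor at most $2$.

This graph is a connected component of a level set of $U$ in $[2\epsilon,1-2\epsilon]\times[0,1]$, so two such graphs are equal or disjoint. Also $g^{-t}(\gamma^u)$ is a segment in $\Delta$ of length at most $1/\tau_{t-1}\le M^{-m/4}$. Hence
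\begin{equation}\label{coarea}
a(\gamma^u):=\sup_{\gamma^u}\frac{\phi\circ g^{-t}}{|\nabla U|}\le C\int_{\gamma^u}\frac{\phi\circ g^{-t}+M^{-m/8}}{|\nabla U|}\,d\,\mathrm{length}.
\end{equation}
In the same way, the backward curve through $z_{t+1}$ crosses a parallelogram $F(A_j^{-1}(Q_1))$ from bottom to top. Its preimage contains an almost vertical graph $\gamma^s\ni z_t$ over $[2\epsilon,1-2\epsilon]$, in a level set of $V$. The number $b(\gamma^s):=\sup_{\gamma^s}\psi\circ g^{m-t}/|\nabla V|$ satisfies the analog of \eqref{coarea}.

A curve $\gamma^u$ meets a curve $\gamma^s$ at most once, and almost orthogonally. By the area formula for the map $(U,V)$, the left side of \eqref{prod} is at most
\[C\iint\ \sum_{\gamma^u\subset\{U=u\}}a(\gamma^u)\sum_{\gamma^s\subset\{V=v\}}b(\gamma^s)\ du\,dv .\]
Now \eqref{prod} follows from \eqref{coarea}, the coarea formula on $Q$, and the invariance of $\P$.
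\end{proof}

\subsection{Long cancellations are rare}\label{secCancel}

\begin{proposition}\label{cancel}
Let $m^-,m^+\ge0$ and $m=m^-+m^+\ge10^6$. Then
\[\P\big(X(-m^-,0)\le\delta m,\ \ X(0,m^+)\le\delta m,\ \ [-m^-,m^+]\text{ is slow}\big)\le M^{-m/2000}.\]
\end{proposition}
\begin{proof}
Fix three directions at mutual angles $\pi/3$. For $z$ in the event, one of them, $e$, is efficient both for the $m^+$ forward steps and for the $m^-$ backward steps, since each condition excludes at most one direction. We use the notation of \S\ref{segments} with a superscript $\pm$, and put $T_j^\pm=D_zg^{\pm j}e$. The definition of the event gives
\begin{equation}\label{small}
\frac{N(-m^-,m^+)}{\tau^-_{m^-}\tau^+_{m^+}}\le4M^{-(1/3-2\delta)m}\le M^{-m/4}.
\end{equation}
The numerator is at least $(\tau^+_{m^+}/\tau^-_{m^-})^{\pm1}$, so $\tau^\pm_{m^\pm}\ge M^{m/8}$.

\medskip\noindent\emph{Step 1: a sum which almost vanishes.}
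Choose a smooth vector field $\bn$ on $\R^2\setminus\{0\}$, homogeneous of degree $-1$, with $\det(T,\bn(T))=1$. By a partition of unity we may ask that $\bn(T)$ be vertical when $T$ is within $\pi/8$ of the horizontal, and horizontal when $T$ is within $\pi/8$ of the vertical. Put
\[\sigma_j^\pm=\det\big(Dg^{\pm1}\bn(T_j^\pm),\bn(T^\pm_{j+1})\big),\quad\text{so that}\quad Dg^{\pm1}\bn(T_j^\pm)=\bn(T^\pm_{j+1})+\sigma_j^\pm T^\pm_{j+1}.\]
Hence $Dg^m\,\bn(T^-_{m^-})=\bn(T^+_{m^+})+\Sigma\, T^+_{m^+}$, where $\Sigma=\sum_{j<m^+}\sigma_j^+-\sum_{j<m^-}\sigma_j^-$. Taking the determinant with $\bn(T^+_{m^+})$ and using \eqref{small}, we get
\begin{equation}\label{Sigma}
|\Sigma|\le CM^{-m/4}.
\end{equation}

\noindent\emph{Step 2: the terms after, before and near a regular index.}
Let $k$ be regular on one side, whose sign we omit. We always have $|\sigma_j|\le CM^{w_j}/(\tau_j\tau_{j+1})=CM^{d_j}\tau_j^{-2}$. By regularity,
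\begin{equation}\label{tail}
|\sigma_j|\le CM^{-1.99(j-k)}\tau_k^{-2}\qquad(j>k).
\end{equation}
For $j<k$, evaluate $\sigma_j$ at $z+se$ for $s\in I$. By Lemma \ref{straight}, each of the first three derivatives in $s$ of $Dg^{\pm1}\circ\gamma_j$, $\bn(\gamma_j')$ and $\bn(\gamma_{j+1}')$ costs a factor at most $CK_{j+1}$. So $|\partial_s^3\sigma_j|\le CM^{d_j}\tau_j^{-2}K_{j+1}^3$, which by \eqref{rate} is at most $CM^{-27-0.4(k-j)}\tau_k$. Thus
\begin{equation}\label{head}
\Big|\partial_s^3\sum_{j<k}\sigma_j\Big|\le M^{-27}\tau_k\quad\text{on }I.
\end{equation}
Near $k$ the two sides differ. By \eqref{slope}, on the backward side $\bn$ is horizontal, and $DF^{-1}$ preserves this direction. On the forward side $\bn(T_j^+)=(0,1/\xi_j)$, where $\xi_j$ is the first coordinate of $T_j^+$. Writing $g=(g_1,g_2)$, we obtain respectively
\begin{equation}\label{near}
|\sigma_j^-|\le CM^{-100}(\tau_k^-)^{-2}\quad(k\le j\le k+5),\qquad\qquad\sigma_k^+=\frac{\partial_yg_1(z_k)}{\xi_k\,\xi_{k+1}}.
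\end{equation}

\noindent\emph{Step 3: patterns.}
For each multiple $h$ of $4$ in $[4,m/10]$, let $k^+$ be the first index with $\tau^+_{k^+}\ge M^h$, and $k^-$ the first with $\tau^-_{k^-}\ge M^{h-2}$. By \eqref{bounds},
\begin{equation}\label{match}
M^{h-2}\le\tau^-_{k^-}\le M^h\le\tau^+_{k^+}\le M^{h+2}.
\end{equation}
So $k^\pm<m^\pm$, and both indices increase strictly with $h$. By \eqref{pliss}, both are regular for at least $m/100$ values of $h$. Call the set of the corresponding triples $(h,k^+,k^-)$ the \emph{pattern} of $z$. There are at most $8^m$ patterns.

Fix $e$, a pattern and a line parallel to $e$. Let $E$ be the set of points of this line which belong to the event and have these data. We shall prove that its length satisfies $|E|\le CM^{-m/1000}$. By Fubini's theorem this gives the proposition, since $C8^mM^{-m/1000}\le M^{-m/2000}$.

\medskip\noindent\emph{Step 4: a cubic relation for each triple.}
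Take a triple $(h,k,k^-)$ of the pattern and $z\in E$. Put $\tau=\tau_k^+(z)$ and $\xi=\xi_k(z)$, so that $\tau/2\le|\xi|\le\tau$. By \eqref{match} and \eqref{head}, on $I=\{|s|\le M^{-0.1}/\tau\}$ the function $\sum_{j<k}\sigma^+_j-\sum_{j<k^-}\sigma_j^-$ differs by at most $M^{-26}\tau^{-2}$ from a polynomial $P(s)$ of degree $\le2$.

Let $z'=z+se\in E$ with $s\in I$. The indices $k$ and $k^-$ are also regular for $z'$. Moreover $\xi_k(z')=\xi(1+O(M^{-10}))$ by Lemma \ref{straight}, and $\tau^-_{k^-}(z')\ge M^{-4}\tau$ by \eqref{match}. At $z'$, use \eqref{tail} for the forward terms $j>k$ and the backward terms $j\ge k^-+6$, and use \eqref{near} for the six remaining backward terms. As $\tau^2\le M^{m/5+4}$, \eqref{Sigma} yields
\[|\sigma_k^+(z')+P(s)|\le M^{-1.9}\tau^{-2}.\]
Let $x_0$ be the first coordinate of $z_k$. The point $z'_k$ lies in a strip $A_i^{-1}(Q)$ with $i/M=x_0+\xi s+O(1/M)$. So \eqref{near}, \eqref{affine} and the choice of $\beta_i$ give
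\[\sigma_k^+(z')=M^{-5/4}\xi^{-2}\big((x_0+\xi s)^3+O(1/M)\big).\]
Thus a monic cubic polynomial in $\xi s$, which does not depend on $z'$, has modulus $O(M^{-0.65})$. So $\xi s$ is within $M^{-0.21}$ of one of its three roots. Consequently $E\cap(z+Ie)$ is covered by three intervals of length $CM^{-0.21}/\tau$.

\medskip\noindent\emph{Step 5: nested covers.}
Let $E_h$ be the open $M^{-h}$-neighborhood of $E$ in the line. For $z\in E$, let $J_z$ be the open middle half of $z+Ie$. The intervals $J_z$ are contained in $E_h$. Since $M^{-h-4}\le M^{-2}/\tau$, they cover $E_{h+4}$, and Step 4 gives $|E_{h+4}\cap J_z|\le CM^{-0.11}|J_z|$. Covering compact subsets of $E_{h+4}$ with multiplicity two, we get $|E_{h+4}|\le M^{-0.1}|E_h|$. This holds for at least $m/100$ multiples $h$ of $4$. Hence $|E|\le CM^{-m/1000}$.
\end{proof}

\subsection{The mean loss remains small at all scales}\label{scales}

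Put $\theta_0=\delta/20$, $\theta_1=\delta/4$, $\ell_0=2^{30}$ and $L=2^{40}$. For a power of two $\ell$, let
\[u_\ell(t)=X(t,t+\ell)/\ell\in[0,3],\qquad\bar u_\ell=\E\,u_\ell(0).\]
Then $|u_\ell(t+1)-u_\ell(t)|\le5/\ell$ and $\bar u_\ell\le\bar u_{2\ell}$. A \emph{scale} is a power of two $\ell\ge\ell_0$. Our aim is:

\begin{proposition}\label{quadratic}
There is an absolute constant $C_0$ such that $\bar u_1\le C_0\epsilon$ and, for every power of two $n$,
\[\bar u_n\le1/C_0\ \Longrightarrow\ \bar u_{2n}\le C_0(\epsilon+\bar u_n^2).\]
\end{proposition}

By \eqref{bounds}, $\|D^2g^{\pm\ell}\|\le\ell M^{4\ell}$ on $\Delta$. So $u_\ell(0)$ and $u_\ell(-\ell)$, as functions of $z$, are $M^{5\ell}$-Lipschitz on segments in $\Delta$. Hence, when $m\ge64\ell$, Proposition \ref{bridge} applies with $\phi$ and $\psi$ equal to $C$-Lipschitz functions of $u_\ell(-\ell)$ and $u_\ell(0)$ respectively.

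We first show that intermediate values of $u_\ell$ are rare, even after summing over the scales. Fix a Lipschitz function $\chi:\R\to[0,1]$ equal to $1$ on $[\theta_0/2,\theta_1]$ and to $0$ outside $[\theta_0/4,2\theta_1]$. Put $p_\ell=\E\,\chi(u_\ell(0))$.

\begin{lemma}\label{intermediate}
If $\bar u_n$ is below a suitable absolute constant, the sum of $p_\ell$ over the scales $\ell\le n/64$ is at most $C(\bar u_n+\epsilon)$.
\end{lemma}
\begin{proof}
Let $\mathcal J_\ell$ be the event that
\[\max_{0\le i\le64}|u_\ell(i\ell)-u_\ell(i\ell+\ell)|>\frac{\theta_0}{1000}\qquad\text{or}\qquad u_{64\ell}(\ell)-\frac1{64}\sum_{i=1}^{64}u_\ell(i\ell)>\theta_1 .\]
The last difference is non-negative, with mean $\bar u_{64\ell}-\bar u_\ell$. The function $\varphi(u)=6u-u^2$ increases on $[0,3]$, and $2u_{2\ell}(0)\ge u_\ell(0)+u_\ell(\ell)$. Therefore
\[\E(u_\ell(0)-u_\ell(\ell))^2\le4\,\E\varphi(u_{2\ell}(0))-4\,\E\varphi(u_\ell(0)).\]
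Both bounds telescope, and Markov's inequality gives $\sum_{\ell\le n/64}\P(\mathcal J_\ell)\le C\bar u_n$.

Outside $\mathcal J_\ell$, if $\chi(u_\ell(0))\ne0$ then $u_{64\ell}(\ell)\le4\theta_1=\delta$ and $u_\ell(65\ell)\ge\theta_0/8$. Apply Proposition \ref{bridge} on $[\ell,65\ell]$, with $\phi=\chi(u_\ell(-\ell))$ and $\psi=\min(1,8u_\ell(0)/\theta_0)$. It gives
\[p_\ell\le\P(\mathcal J_\ell)+Cp_\ell\,\bar u_n+M^{-\ell}.\]
When $C\bar u_n\le1/2$ the middle term is absorbed by the left side. It remains to sum over $\ell$.
\end{proof}

An \emph{$\ell$-run} is a time interval of length at least $100\ell$ on which $u_\ell\le\theta_1$. It is \emph{closed} if $u_\ell\ge\theta_0$ at both endpoints. We have:
\begin{equation}\label{closed}
\begin{array}{l}\text{if $u_\ell(s)\ge\theta_0$, $u_\ell(s')\ge\theta_0$ and $[s,s']$ contains an $\ell$-run,}\\ \text{then $[s,s']$ contains a closed $\ell$-run.}\end{array}
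\end{equation}
Indeed, extend the run on each side until $u_\ell\ge\theta_0$. It remains a run because $\theta_0+5/\ell\le\theta_1$.

Consider the following events, where $\ell$ is a scale.
\begin{itemize}
\item $\mathcal Z_0$: some $z_j$ with $|j|\le L\ell_0$ is outside $G_3$.
\item $\mathcal C_\ell$: there are $a\le t\le b$ in $[-2L\ell,2L\ell]$ such that $b-a\ge\ell$, the interval $[a,b]$ is slow, and both $X(a,t)$ and $X(t,b)$ are at most $\delta(b-a)$.
\item $\mathcal R_\ell$: the interval $[-2L\ell,2L\ell]$ contains a closed $\ell$-run.
\end{itemize}

\begin{lemma}\label{events}
We have $\P(\mathcal Z_0)+\sum_\ell\P(\mathcal C_\ell)\le C\epsilon$ and $\P(\mathcal R_\ell)\le C(p_\ell^2+M^{-\ell})$.
\end{lemma}
\begin{proof}
The bound for $\mathcal Z_0$ follows from the invariance of $\P$. Proposition \ref{cancel} gives $\P(\mathcal C_\ell)\le C\ell^3M^{-\ell/2000}$.

On $\mathcal R_\ell$, move each endpoint of the closed run inward by at most $\theta_0\ell/10$. By Lemma \ref{glue}(i), this yields at least $(\theta_0\ell/10)^2$ pairs $(s,s')$ in $[-2L\ell,2L\ell]$ with $s'-s\ge99\ell$ and
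\[\chi(u_\ell(s))=\chi(u_\ell(s'))=1,\qquad X(s+\ell,s')\le\delta(s'-s-\ell).\]
By Proposition \ref{bridge}, a given pair has these properties with probability at most $Cp_\ell^2+M^{-\ell}$. There are at most $C\ell^2$ pairs, so Markov's inequality concludes.
\end{proof}

Fix $n$. Let $\mathcal Z$ be the union of $\mathcal Z_0$ and of the events $\mathcal C_\ell$ and $\mathcal R_\ell$ for all scales $\ell\le2n/L$. A time $t$ is \emph{marked} if $z_t\in\mathcal Z$. It is \emph{$\ell$-deep} if $[t-300\ell,t+300\ell]$ contains no $\ell$-run.

\begin{lemma}\label{deep}
A time which is $\ell$-deep for some scale $\ell\le2n/L$ is marked.
\end{lemma}
\begin{proof}
Suppose that the time $0$ is not marked. By \eqref{cone} it is not $\ell_0$-deep. Assume that it is not $\ell$-deep for a scale $\ell\le 2n/L$. Then $[-300\ell,300\ell]$ contains an $\ell$-run, and $\mathcal R_\ell$ does not occur. By \eqref{closed}, $u_\ell<\theta_0$ on the whole of $[-600\ell,-300\ell]$ or on the whole of $[300\ell,600\ell]$. By Lemma \ref{glue}(i), $u_{2\ell}\le4\theta_0\le\theta_1$ on a subinterval of length $299\ell$. This is a $2\ell$-run, so $0$ is not $2\ell$-deep. We conclude by induction.
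\end{proof}

\begin{lemma}\label{slow}
If $[a,b]$ is slow and $m=b-a\le2n$, then $[a,b)$ contains at least $\delta m/10$ marked times.
\end{lemma}
\begin{proof}
We may assume that some time of $[a,b)$ is not marked. By \eqref{cone}, $m\ge L\ell_0$. Let $\ell$ be the scale with $L\ell\le m<2L\ell$. As $\mathcal R_\ell$ and $\mathcal C_\ell$ fail at the unmarked time, $[a,b]$ contains no closed $\ell$-run, and no time $t$ with $X(a,t)\le\delta m$ and $X(t,b)\le\delta m$.

Let $s$ and $s'$ be the first and the last time of $[a,b-\ell]$ at which $u_\ell\ge\theta_0$. They exist by Lemma \ref{glue}(i), since $[a,b]$ is slow. The same lemma gives
\[X(a,s)\le\delta m/5,\qquad X(s,b)\le\delta m/5+5(s'-s+\ell).\]
So $X(s,b)>\delta m$, whence $s'-s+\ell>4\delta m/25$. Since $\ell\le m/L$, we get $s'-s-600\ell\ge\delta m/10$. By \eqref{closed}, $[s,s']$ contains no $\ell$-run. So the times of $[s+300\ell,s'-300\ell]$ are $\ell$-deep, and they are marked by Lemma \ref{deep}.
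\end{proof}

\begin{proof}[Proof of Proposition \ref{quadratic}]
The bound on $\bar u_1$ follows from \eqref{cone}. Let $B$ be the set of times which belong to a slow subinterval of $[0,2n]$. By Lemma \ref{slow} and a cover of multiplicity two, $\#B$ is at most $C$ times the number of marked times in $[0,2n)$.

Cut $[0,2n]$ at all the interior times outside $B$. A piece of length at least two has a loss at most six times the number of its interior times, and these belong to $B$. Applying Lemma \ref{glue}(ii) at each cut, we get
\[X(0,2n)\le\sum_{j=0}^{2n-1}X(j,j+1)+6\,\#B+2n\log_M2 .\]
Taking means gives $\bar u_{2n}\le C\epsilon+C\,\P(\mathcal Z)$. Since $2n/L\le n/64$, Lemmas \ref{events} and \ref{intermediate} give $\P(\mathcal Z)\le C\epsilon+C(\sum p_\ell)^2\le C(\epsilon+\bar u_n^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{robust}]
If $4C_0^2\epsilon\le1$, Proposition \ref{quadratic} gives by induction $\bar u_n\le2C_0\epsilon$ for every power of two $n$. By Kingman's theorem, $X(0,n)/n$ converges almost everywhere to a non-negative limit with mean at most $2C_0\epsilon$. Since $w\ge1$, this limit is at least $1-\Lambda/\log M$. Hence $\P(\Lambda<\frac12\log M)\le4C_0\epsilon$. As $\Leb(\Delta)\ge1$ and $\Leb(W)=(1+6\epsilon)^2$, the theorem follows for $\epsilon$ small.
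\end{proof}

\section{Applications of the construction}

From Section \ref{chaos} we keep only $W$, $F$ and $\cV$. A \emph{renormalized iterate} of $f$ is a map $\iota^{-1}\circ f^j\circ\iota|W$, where $j\ge1$ and $\iota$ is a smooth embedding, with constant Jacobian, of an open neighborhood of $W$ whose image contains $f^j(\iota(W))$. Having a renormalized iterate in $\cV$ is a $C^4$-open condition. By Theorem \ref{robust}, it implies positive metric entropy.

\subsection{Renormalization near an invariant circle}\label{renorm}

An embedded circle $\gamma$ is a \emph{twisting circle} of $f$, with period $q$ and angle $\alpha$, if $\gamma,\dots,f^{q-1}(\gamma)$ are disjoint and if, in some symplectic $C^r$ coordinates $(x,y)\in\R/\Z\times\R$ defined near $\gamma=\{y=0\}$,
\[f^q(x,y)=(x+\alpha+c(x)y,\ y)+O(y^2),\qquad\int c\,dx\ne0 .\]
We denote by $\phi_H^t$ the flow of a Hamiltonian $H$, with $\dot x=\partial_yH$ and $\dot y=-\partial_xH$. We use three known results.

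\begin{itemize}
\item[(KAM)] A non-degenerate elliptic periodic point of $f\in\Diff^r_\Omega(S)$ is surrounded by twisting circles with Diophantine angle, which fill a set of positive area. Each of them persists, with the same angle, on a neighborhood of $f$. Along a $C^r$ family in this neighborhood, the circle and its coordinates are $C^r$ jointly with the parameter. See \cite{SM71,Bo86,LGJV05}.
\item[(CG)] On a real analytic manifold, a function which is analytic near a closed analytic submanifold has the same $1$-jet along it as some global analytic function. Analytic functions are $C^\infty$-dense on compact sets. See \cite{Ca57,Gr58}.
\item[(T)] A smooth symplectic diffeomorphism of $\R^2$ can be $C^4$-approximated on any compact set by compositions of H\'enon maps $(u,u')\mapsto(u',-u+P(u'))$, with $P$ polynomial \cite{Tu03}.
\end{itemize}

\begin{proposition}\label{universal}
Let $(f_a)$ be a $k$-family with twisting circles of fixed period and angle, whose coordinates are $C^r$ jointly with $a$. Then every neighborhood of $(f_a)$ contains a family all of whose members have a renormalized iterate in $\cV$.
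\end{proposition}

The idea is to create bottlenecks on the circle. While an orbit crosses them, it accumulates so much twist that a very small kick has an effect of order one.

\begin{proof}
We omit $a$ from the notation. All perturbations are $C^r$ jointly with $a$, and all estimates are uniform in $a$. Constants are no longer absolute.

For a trigonometric polynomial $u$, there is a $C^r$ Hamiltonian $H[u]$ on $S$ which equals $u(x)y+O(y^2)$ near $\gamma$, and has zero $1$-jet along $f(\gamma),\dots,f^{q-1}(\gamma)$. If $r=\omega$ this follows from (CG), applied to the product of $S$ with a neighborhood of $[0,1]^k$; if $r=\infty$ a cut-off suffices. The flow of $H[u]$ induces the flow of $u\,\partial_x$ on $\gamma$, and fixes the other $q-1$ circles pointwise.

\medskip\noindent\emph{Step 1: a rational angle.}
Replace $f$ by $\phi^s_{H[1]}\circ f$, where $s$ is small and $\alpha+s=p/n$ is an irreducible fraction with $n$ large. Put $N=qn$. At each point $(j/n,0)$, the derivative of $f^N$ is a shear. Its coefficient is $\sum_ic(i/n)$, for the new function $c$. This is not zero, being $n$ times a Riemann sum of a non-zero integral.

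\medskip\noindent\emph{Step 2: bottlenecks.}
Fix $\kappa>0$ small. For $\mu\ge0$ put
\[v(x)=\kappa\sin^2(\pi nx)+\mu,\qquad h_\mu=\phi^{1/n}_{\kappa H[\sin^2(\pi nx)]+\mu H[1]}\circ f .\]
Since $v$ is $1/n$-periodic, $h_\mu^N$ agrees on $\gamma$ with the time-one map $L_\mu$ of the Hamiltonian $v(x)y$. In particular
\[h_0^N\circ L_0^{-1}(x,y)=(x+\hat c(x)y,\ y)+O(y^2).\]
By Step 1, for $\kappa$ small the numbers $\hat c(j/n)$ are non-zero and have the same sign. As $s$ and $\kappa$ are arbitrarily small, it suffices to approximate $h_0$.

We let $\mu\to0$ along a sequence for which $T=\int_0^{1/n}dx/v\asymp\mu^{-1/2}$ is an integer. The measure $\mu^{5/2}v^{-3}dx$ tends to a positive multiple of $\sum_j\delta_{j/n}$. So the number
\[\eta=\Big(\int_{\R/\Z}\hat c\,v^{-3}dx\Big)^{-1}\]
satisfies $|\eta|\asymp\mu^{5/2}$. It tends to $0$ in the $C^r$ topology as a function of $a$; for $r=\omega$ the convergence is uniform on a complex neighborhood of $[0,1]^k$. We use the coordinates
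\[t=\int_{1/(2n)}^x\frac{dx}v\in\R/nT\Z,\qquad Y=\frac{v(x)\,y}\eta,\]
which have constant Jacobian. In these coordinates $L_\mu(t,Y)=(t+1,Y)$, and $h^q_\mu$ acts on $\gamma$ by $t\mapsto t+pT+1/n$. As $\mu\to0$, the function $t$ converges smoothly on compact subsets of the arc $0<x<1/n$ to a diffeomorphism $t^0$ from this arc onto $\R$.

\medskip\noindent\emph{Step 3: the kick.}
By (T), there are H\'enon maps with polynomials $P_1,\dots,P_m$ whose composition, restricted to $W$, belongs to $\cV$. Let $R$ be such that $W$ and its successive images lie in $(-R,R)^2$. Choose distinct points $t_i\in(0,1/n)$, $i\in\Z/m\Z$, and $\sigma>0$ small. There is a smooth function $V$, compactly supported in $(0,1/n)$, such that
\[2t-V'(t)=t_{i-1}+t_{i+1}+\sigma P_i(u)\qquad\text{for }t=t_i+\sigma u,\ |u|\le R .\]
Put $\Phi(t,Y)=(t+Y,\ Y-V'(t+Y))$. In the charts $(t,t+Y)=(t_{i-1}+\sigma u,\ t_i+\sigma u')$, the map $\Phi$ from the $i$-th chart to the next one is the $i$-th H\'enon map. So $\Phi^m$, read in the first chart, is the chosen composition.

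Let $H^*$ be a smooth function on $S$ which vanishes near the other $q-1$ circles, equals $V\circ t^0$ on the arc $0<x<1/n$ of $\gamma$, and vanishes on the rest of $\gamma$. Given $\zeta>0$, fix a $C^r$ function $H$ which is $\zeta$-close to $H^*$ in the $C^5$ norm, and put
\[g=\phi_H^\eta\circ h_\mu .\]
Then $g\to h_0$ in the $C^r$ topology as $\mu\to0$. It remains to prove the following claim: on each compact subset of $\{0<t<1/n,\ 0<t+Y<1/n\}$,
\begin{equation}\label{claim}
\limsup_{\mu\to0}\|g^{NnT}-\Phi\|_{C^4}=O(\zeta).
\end{equation}
Indeed, taking $\zeta$ and then $\mu$ small, the iterate $g^{NnTm}$ read in the first chart belongs to $\cV$.

\medskip\noindent\emph{Step 4: one iterate of $g^N$.}
Let $\bar H(x)$ be the restriction to $\gamma$ of $\sum_{j=0}^{N-1}H\circ h_0^{-j}$. Write $g^N\circ L_\mu^{-1}(x,y)=(x+\xi,y+\upsilon)$. Treating $\mu$ and $\eta$ as independent variables, Taylor's formula gives
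\[\xi=\hat c(x)y+O(y^2,\mu y,\eta),\qquad\upsilon=-\eta\bar H'(x)+O(y^2,\eta y,\eta\mu,\eta^2).\]
Here $O(\dots)$ denotes a combination of the listed terms whose coefficients are smooth functions of $(x,y,\mu,\eta)$.

Let $\cB$ be the algebra of functions of $(t,Y)$, $|Y|\le2$, which are bounded with each of their derivatives, uniformly as $\mu\to0$. We have $\partial_tx=v$, $v\ge\mu$ and $|v'|=O(\sqrt v)$. So $\cB$ contains the smooth functions of $x$, and also $\mu/v$ and $\sqrt\mu\,v'/v$, because
\[\partial_t(\mu/v)=-v'\cdot\mu/v,\qquad\partial_t(\sqrt\mu\,v'/v)=\sqrt\mu\,v''-v'\cdot\sqrt\mu\,v'/v .\]
Hence $y=\eta Y/v$ and $\xi$ belong to $\mu^{3/2}\cB$. By Taylor's formula, $v(x+\theta\xi)/v(x)\in1+\mu\cB$, uniformly in $\theta\in[0,1]$. So the new values of $t$ and $Y$ lie in $t+(\xi/v)(1+\mu\cB)$ and $(Y+v\upsilon/\eta)(1+\mu\cB)$ respectively. Using $vy^2/\eta=Yy$, we obtain
\begin{equation}\label{onestep}
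g^N\circ L_\mu^{-1}(t,Y)\in\big(t+b(t)Y,\ Y-\partial_t\bar H\big)+\mu\cB\times\mu\cB,\qquad b:=\eta\,\hat c/v^2 .
\end{equation}
Moreover $b\in\mu^{1/2}\cB$, and $\partial_tb=\eta\hat c'/v-2\eta\hat c\,v'/v^2\in\mu\cB$.

\medskip\noindent\emph{Step 5: one turn around the circle.}
Define $\bar H^*$ from $H^*$ as $\bar H$ was defined from $H$. It is the sum of the $n$ terms $H^*\circ h_0^{-qj}|\gamma$, $0\le j<n$. For $\mu$ small, the $j$-th term is supported in the set where $t\in jpT+(j/n,(j+1)/n)$. Since $T$ is an integer, only the term $j=0$ contributes on $\Z+(0,1/n)$, and this term converges smoothly to $V(t)$.

Let $v_i$ be the value of $v$ at $t=i$. As $\partial_t\log v=v'$ is bounded, $\partial_t(\bar H-\bar H^*)$ has $C^4$ norm $O(\zeta v_i)$ on $[i,i+1]$, and $\sum_{i=1}^{nT}v_i=O(\int v\,dt)=O(1)$.

Write the $i$-th iterate of a point under $g^N$ as $(i+s,Y)$, with $s\in(0,1/n)$. By \eqref{onestep}, the $i$-th step is
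\[\begin{array}{ll}(s,Y)\mapsto(s+b(i)Y,\ Y)&\text{if }1\le i<nT,\\[2pt](s,Y)\mapsto(s,\ Y-V'(s))+o(1)&\text{if }i=nT,\end{array}\]
up to an error of $C^4$ norm $O(\zeta v_i)+O(\mu)$. Only the constant in $O(\mu)$ depends on $H$. As $T\asymp\mu^{-1/2}$, these errors sum to $O(\zeta)+o(1)$.

The signed measure $b\,dt=\eta\hat c\,v^{-3}dx$ has total mass $1$, and its negative part tends to $0$. Since $\partial_tb\in\mu\cB$, the partial sums of the $b(i)$ lie in $[-o(1),1+o(1)]$ and their total tends to $1$. So, without the errors, $s$ stays between $t$ and $t+Y$ up to $o(1)$, and the composition of the $nT$ steps tends to $\Phi$.

To take the errors into account, conjugate by the partial products of the shears, which are bounded linear maps. The first $nT-1$ steps become maps whose $C^4$ distances to the identity sum to $O(\zeta)+o(1)$. By the chain rule and Gr\"onwall's inequality, all their partial compositions are $O(\zeta)+o(1)$-close to the identity in $C^4$. In particular $s$ does remain in $(0,1/n)$. Composing with the last step proves \eqref{claim}.
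\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{families}}\label{end1}

Define $\cO^r$ as the set of maps in $\Diff^r_\Omega(S)$ which have both a non-degenerate elliptic periodic point and a renormalized iterate in $\cV$. This set is $C^4$-open. Its elements have positive metric entropy by Theorem \ref{robust}, and elliptic islands by (KAM).

\begin{proof}[Proof of Theorem \ref{families}]
Let $\cU$ be an open neighborhood of $f$ on which the non-degenerate elliptic point persists, as well as one of the twisting circles given by (KAM). Among the families in $\cU$, those with values in $\cO^r$ form an open set, since $[0,1]^k$ is compact. This set is dense by Proposition \ref{universal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f$ have a non-hyperbolic periodic point. Finite jets of an analytic Hamiltonian can be prescribed on its orbit. So, composing $f$ with short-time flows, we can compose the derivative of the return map with a small rotation, and then change the first Birkhoff invariant. This makes the point elliptic and non-degenerate. By Theorem \ref{families} with $k=0$, the resulting map belongs to the closure of $\cO^r$. Hence so does $f$.
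\end{proof}

\subsection{Proof of Corollaries \ref{disk} and \ref{isotopy}}\label{end2}

\begin{proof}[Proof of Corollary \ref{disk}]
Let $f$ be the flow of the Hamiltonian $|z|^4$ at a small positive time. The circle $|z|=1/2$ is twisting, with $x$ the normalized angle and $y=\pi(1/4-|z|^2)$. We run the proof of Proposition \ref{universal} with polynomial Hamiltonians which vanish on the unit circle. Take $H[u]=\frac43(1-|z|^2)\,y\,\tilde u(z)$, where $\tilde u$ is a polynomial extension of $u$. Take $H^*$ supported in the open disk, and let $H$ be the product of $1-|z|^2$ with a polynomial approximation of $H^*/(1-|z|^2)$.

The resulting map preserves the disk and has a renormalized iterate in $\cV$. It is the composition of four time-one maps of polynomial Hamiltonians. Each of these Hamiltonians is made arbitrarily small after its degree has been fixed. So the composition is holomorphic, and as close to the identity as we wish, on the ball of radius $R$.
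\end{proof}

\begin{proof}[Proof of Corollary \ref{isotopy}]
Apply Theorem \ref{robust} with $\varepsilon/2$. The surface $S$ contains smooth closed disks of almost full area. By Moser's theorem \cite{Mo65}, $W$ embeds with constant Jacobian in the interior of such a disk $\Delta'$, with image of area at least $(1-\varepsilon/2)\Leb(S)$.

The given isotopy class contains a diffeomorphism equal to the identity near $\Delta'$. By Moser's theorem in the complement of $\Delta'$, it can be chosen symplectic. Compose it with the copy of $F$, and with an integrable twist which has a non-degenerate elliptic fixed point and is supported in a small disk of $\Delta'$ disjoint from the copy of $W$. This does not change the isotopy class. By Theorem \ref{robust} and (KAM), every smooth symplectic map which is $C^4$-close to the result has the required properties.

It remains to see that some of these maps are analytic. By \cite{Gr58}, our map can be $C^\infty$-approximated by an analytic diffeomorphism $h$. The form $h^*\Omega-\Omega$ is exact, analytic and $C^\infty$-small. Hodge theory for an analytic metric gives it an analytic, $C^\infty$-small primitive. Moser's isotopy for this primitive is analytic and close to the identity, and it corrects $h$ to a symplectic map.
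\end{proof}

\end{document}
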